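# Extreme gaps between Frobenius eigenvalues over a fixed finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a finite field. We study the Frobenius eigenvalues of a random principally polarized abelian variety of dimension $g$ which is simple, ordinary, and has the smallest possible endomorphism ring. Let $n=2g$ tend to infinity. We prove that the smallest gap between the eigenangles has order $n^{-4/3}$, that the largest is asymptotic to $\sqrt{32\log n}/n$, and that the typical gaps follow the GUE law. These are the predictions of random matrix theory for zeros of zeta functions. The results are unconditional and hold over every finite field, including $\mathbb F_2$.

## 1. Introduction

Do the zeros of zeta functions have the extreme gaps predicted by random matrices? Continuing work of Vinson [27], Ben Arous and Bourgade [2] showed that the smallest gaps of an $n\times n$ Haar unitary matrix have order $n^{-4/3}$ and that the largest are asymptotic to $\sqrt{32\log n}/n$. They proposed the same behavior for the Riemann zeta function and found good numerical agreement. The matrix side has since been developed further, with Gumbel fluctuations for the largest gap [13] and universality results for Wigner matrices [5, 23].

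On the arithmetic side, even the law of a typical gap (the Montgomery–Odlyzko law) is conjectural for $\zeta$. Katz and Sarnak [20] proved this law for curves, abelian varieties and other families over $\mathbb F_q$, provided that $q\to\infty$ first. In that limit, Deligne's equidistribution theorem replaces Frobenius by a Haar matrix of fixed size.

The analogue of moving up the critical line is to keep $q$ fixed and let the number of zeros grow. Katz and Sarnak asked whether the law survives in this regime [20, Chapter 12]. Known results at fixed $q$ concern mesoscopic counts [12], test functions of restricted Fourier support [11], or moments of order bounded in terms of $q$ [3, 26]. Band-limited information of this kind does not determine the gap distribution [22].

We prove the Montgomery–Odlyzko law, and the predicted sizes of both extreme gaps, for a natural family of abelian varieties over any fixed finite field. To our knowledge, none of these statements was known for a moduli family at fixed $q$.

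The heuristic reason is that the symplectic eigenvalue density is the square of a determinant $D$. One factor $D$ is the Jacobian from the roots of a polynomial to its coefficients, so it gives the density of integer Weil polynomials [9, 28]. The other is the square root of a discriminant in the class number formula, which counts the varieties with a given polynomial. Howe [16] gave this heuristic for fixed $g$ and large $q$; see also [1, 14].

At fixed $q$ there are two difficulties. First, the lattice of integer polynomials does not become fine: the trace of Frobenius, for instance, is an integer of bounded typical size. Second, each polynomial is weighted by an $L$-value at $1$ for a field of degree $2g$. General bounds determine that value only up to a factor $e^{O(g\log g)}$, and we need a bounded factor.

After stating the results, we treat the small gaps in Section 2 and the large gaps in Section 3, assuming a comparison theorem. Sections 4 and 5 resolve the two difficulties and prove that theorem.

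### 1.1. Abelian varieties

Fix a power $q$ of a prime $p$. The positive constants $c,C$ depend only on $q$ unless stated otherwise, and $g$ is always large in terms of the fixed parameters.

An abelian variety $A/\mathbb F_q$ has a Frobenius endomorphism $F$ and a Verschiebung $V=q/F$. Let $\mathcal A_g$ be the set of isomorphism classes of principally polarized abelian varieties of dimension $g$ over $\mathbb F_q$ which are simple over $\mathbb F_q$, ordinary, and satisfy
$$\operatorname{End}_{\mathbb F_q}(A)=\mathbb Z[F,V].$$
As usual, each polarized variety has mass $1/|\mathrm{Aut}|$. Write $|\mathcal A_g|$ for the total mass and $\mathbb P_g$ for the resulting probability measure.

We will show that $|\mathcal A_g|$ has order $q^{g(g+1)/2}$, the size suggested by the dimension of the moduli space. Some restriction on endomorphisms is expected to be necessary. Lipnowski and Tsimerman [24] found that a power of a single elliptic curve can carry $\exp(cg^2\log g)$ principal polarizations, and its eigenvalues are all repeated.

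For $A\in\mathcal A_g$, the Frobenius eigenvalues are the inverse zeros of the weight one factor of the zeta function of $A$. They have the form $\sqrt q\,e^{\pm \mathrm i\theta_j}$, with $\theta$ in
$$W=\{0<\theta_1<\dots<\theta_g<\pi\}.$$
Put $n=2g$, $\theta_0=0$, $\theta_{g+1}=\pi$ and $\delta_i=\theta_{i+1}-\theta_i$. Among $\delta_1,\dots,\delta_{g-1}$, let $t_k$ be the $k$th smallest and $\mathcal T_k$ the $k$th largest. All limits below are for $g\to\infty$ with $q$ fixed.

**Theorem 1.1.** *The smallest gap has order $n^{-4/3}$:*
$$\lim_{x\to\infty}\liminf_{g\to\infty}\mathbb P_g\big(x^{-1}\le n^{4/3}t_1\le x\big)=1 .$$
*Moreover, if $k\to\infty$ and $k=o(g)$, then $n^{4/3}t_k/(144\pi k)^{1/3}\to1$ in $\mathbb P_g$-probability.*

The constant $144\pi$ is twice the constant $72\pi$ of [2], because the angles fill only half of the circle.

**Theorem 1.2.** *If $k=g^{o(1)}$, then*
$$\frac{n}{\sqrt{32\log n}}\,\mathcal T_k\to1\qquad\text{in }\mathbb P_g\text{-probability}.$$

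**Theorem 1.3.** *The Kolmogorov distance between the empirical distribution of $(g\delta_i/\pi)_{1\le i<g}$ and the GUE spacing distribution tends to $0$ in $\mathbb P_g$-probability.*

### 1.2. The symplectic group

The eigenangles of a Haar matrix in $\mathrm{USp}(2g)$ have the law $\mu=(2\pi)^{-g}D(\theta)^2\,d\theta$ on $W$, where
$$D(\theta)=\big|\det(2\sin j\theta_i)_{1\le i,j\le g}\big|=\prod_i2\sin\theta_i\prod_{i<j}|2\cos\theta_i-2\cos\theta_j|.$$
The Frobenius angles take finitely many values, so a comparison with $\mu$ must allow a slight distortion. For $E\subset W$, let $E^*$ be the set of $\theta'\in W$ for which some $\theta\in E$ satisfies
$$|\delta_i(\theta')-\delta_i(\theta)|<g^{-1/2}\delta_i(\theta)+g^{-4},\qquad 0\le i\le g .$$

**Theorem 1.4.** *For large $g$,*
$$c\,q^{g(g+1)/2}\le|\mathcal A_g|\le C\,q^{g(g+1)/2},$$
*and every $E\subset W$ satisfies*
$$\mathbb P_g(\theta\in E)\le C\mu(E^*)^{1/4}+e^{-g}.$$

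This distortion changes each ordered gap by a factor $1+O(g^{-1/2})$ and an additive error of at most $g^{-4}$. Also, the GUE spacing distribution is continuous. It is therefore enough to prove Theorems 1.1–1.3 with $\mu$ in place of $\mathbb P_g$. For Theorem 1.3, that statement is a theorem of Katz and Sarnak [20, Chapter 1].

### 1.3. The $\zeta$ zeros and open questions

Much less is known for the Riemann zeta function. Gaps below $1/2+\varepsilon$ times the mean occur infinitely often [4, 10], and so do gaps above $3.63$ times the mean, on the Riemann hypothesis [10]. In our family, the corresponding ratios have the conjectured orders $n^{-1/3}$ and $\sqrt{\log n}$.

Our method does not reach Jacobians, so the question of Katz and Sarnak remains open for curves. We do not treat larger endomorphism rings. Nor do we obtain the Poisson and Gumbel limit laws of the extreme gaps, because the class numbers are controlled only up to a bounded factor.

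## 2. Small gaps

Under $\mu$, the angles form a determinantal process on $(0,\pi)$ with kernel
$$K^{\rm Sp}(x,y)=\langle\varphi(x),\varphi(y)\rangle,\qquad \varphi(x)=\sqrt{2/\pi}\,(\sin jx)_{1\le j\le g}.$$
Let $\rho_k$ denote its correlation functions. Note that $\rho_1\le g$.

*Proof of Theorem 1.1.* The function $\rho_2$ is a Gram determinant, and $\|\varphi^{(j)}\|^2\le g^{2j+1}$. Hence, for $0<v\le1/g$,
$$\rho_2(x,x+v)=v^2\big(\|\varphi\|^2\|\varphi'\|^2-\langle\varphi,\varphi'\rangle^2\big)(x)+O(g^5v^3).$$
For fixed $x\in(0,\pi)$ we have $\|\varphi\|^2\sim g/\pi$, $\|\varphi'\|^2\sim g^3/(3\pi)$ and $\langle\varphi,\varphi'\rangle=o(g^2)$.

Let $N$ count the pairs of angles at distance at most $h$, where $gh\to0$. By dominated convergence,
$$\mathbb E_\mu N=(1+o(1))\frac{n^4h^3}{144\pi}.$$
As in [2], the Hadamard–Fischer inequality gives $\rho_4\le\rho_2\otimes\rho_2$ and $\rho_3\le\rho_2\otimes\rho_1$. Thus the expected number of triples of diameter at most $2h$ is $O(gh\,\mathbb E_\mu N)$, and
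$$\operatorname{Var}_\mu N\le(1+o(1))\,\mathbb E_\mu N .$$

We have $N\ge1$ exactly when $t_1\le h$, so the inequalities of Markov and Chebyshev give the first assertion under $\mu$. The bound on triples also shows that $N$ differs from $\#\{1\le i<g:\delta_i\le h\}$ by $o(\mathbb E_\mu N)$ in mean. Taking $h=(1\pm\varepsilon)(144\pi k)^{1/3}n^{-4/3}$ gives the second assertion under $\mu$. Theorem 1.4 transfers both to $\mathbb P_g$. ∎

## 3. Large gaps

Let $K^{\rm U}(x)=\frac1{2\pi}\sum_{|j|\le g}e^{\mathrm ijx}$ be the kernel of $\mathrm U(n+1)$. Then
$$K^{\rm Sp}(x,y)=K^{\rm U}(x-y)-K^{\rm U}(x+y).$$
A subscript $I$ denotes restriction to $L^2(I)$. Put $h=\sqrt{32\log n}/n$. For fixed $a>0$ and an interval $I$ of length $ah$, the Toeplitz asymptotics of [7] (see [2, (3.1)]) give
$$\det(1-K^{\rm U}_I)=n^{-a^2+o(1)}.\tag{3.1}$$

**Lemma 3.1.** *Uniformly in intervals $I\subset[0,\pi]$ of length $ah$, the $\mu$-probability that $I$ contains no angle is at most $n^{-a^2+o(1)}$. It equals $n^{-a^2+o(1)}$ if $a<1$ and $I\subset[\pi/4,3\pi/4]$.*

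*Proof.* The probability is $\det(1-K^{\rm Sp}_I)$. The kernel $K^{\rm U}(x-y)+K^{\rm U}(x+y)$ is a projection on $L^2(0,\pi)$, so $K^{\rm Sp}_I\ge2K^{\rm U}_I-1$. If $\lambda_i$ are the eigenvalues of $K^{\rm U}_I$, the min-max principle gives
$$\det(1-K^{\rm Sp}_I)\le\prod_i\min\big(1,2(1-\lambda_i)\big)\le\prod_i(1-\lambda_i)(1+2\lambda_i).$$
Since $\sum_i\lambda_i=O(\sqrt{\log n})$, the upper bound follows from (3.1).

On $[\pi/2,3\pi/2]$, the function $1/\sin(x/2)$ agrees with a smooth periodic function. So on that interval $K^{\rm U}$ is a sum of exponentials $e^{\mathrm i\omega x}$ whose coefficients have bounded $\ell^1$ norm. Each kernel $e^{\mathrm i\omega(x+y)}$ has trace norm $|I|$ on $L^2(I)$. Hence $\|K^{\rm Sp}_I-K^{\rm U}_I\|_1\le C|I|$ for $I\subset[\pi/4,3\pi/4]$. By the inequality
$$|\det(1-A)-\det(1-B)|\le\|A-B\|_1e^{1+\|A\|_1+\|B\|_1},$$
the two determinants differ by at most $n^{-1+o(1)}$. ∎

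*Proof of Theorem 1.2.* We follow the second moment argument of [2], under $\mu$. Fix a small $\varepsilon>0$.

A gap longer than $(1+2\varepsilon)h$ contains one of $O_\varepsilon(n)$ fixed intervals of length $(1+\varepsilon)h$. By Lemma 3.1, there is no such gap with probability tending to one.

Next take $n^{1-o(1)}$ disjoint intervals of length $(1-\varepsilon)h$ in $[\pi/4,3\pi/4]$, and let $N$ count the empty ones. Lemma 3.1 gives $\mathbb E_\mu N\ge n^\varepsilon$. Fischer's inequality for the nonnegative operator $1-K^{\rm Sp}$ shows that the emptiness events of disjoint intervals are negatively correlated. So $\operatorname{Var}_\mu N\le\mathbb E_\mu N$, and $N\ge n^\varepsilon/2$ with probability tending to one.

By the upper bound, these empty intervals lie in distinct gaps $\delta_i$ with $1\le i<g$. This proves the statement under $\mu$, and Theorem 1.4 transfers it. ∎

## 4. Weil polynomials

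We identify $\theta\in W$ with the polynomial
$$f_\theta(x)=\prod_i(x-2\sqrt q\cos\theta_i)=x^g+a_1x^{g-1}+\dots+a_g .$$
Let $\mathcal Z$ be the set of monic integer polynomials of degree $g$, and let $\mathcal W=\mathcal W_g=W\cap\mathcal Z$. Define the weight
$$w(\theta)=(2\pi)^{-g}q^{-g(g+1)/4}D(\theta).$$
Call $\theta$ *balanced* if $|\theta_i-\pi i/g|\le g^{-1/3}$ for $1\le i\le g$.

The low degree coefficients of $f_\theta$ can be changed a great deal with almost no effect on its roots. To use this, put $m=\lfloor g/100\rfloor$ and $H=\lceil e^m\rceil$, and let
$$u(x)=\sum_{0\le j<m}u_jx^j.\tag{4.1}$$
Here the $u_j$ are independent, and each is a sum of $2g$ independent uniform variables on $\{-H,\dots,H\}$. From now on, $\mathbb P$ and $\mathbb E$ refer to $u$.

**Proposition 4.1.**

(a) *We have $D\le e^{Cg\log g}$ on $W$, and $|\mathcal W_j|\le e^{Cj}q^{j(j+1)/4}$ for all $j\ge1$. The unbalanced elements of $\mathcal W$ have total weight at most $\exp(-g^{6/5})$.*

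(b) *For every $E\subset W$, the balanced elements of $\mathcal W\cap E$ have total weight at most $C\mu(E^*)^{1/2}$.*

(c) *For every $\Phi:\mathcal Z\to[0,\infty)$,*
$$\sum_{f\in\mathcal W\ \mathrm{balanced}}w(f)\Phi(f)\le C\sup_{f_0\in\mathcal Z}\mathbb E\,\Phi(f_0+u),\qquad \sum_{f\in\mathcal W}w(f)\Phi(f)\ge c\inf_{f_0\in\mathcal Z}\mathbb E\,\Phi(f_0+u).$$

### 4.1. Traces as coordinates

Let $\tau_k=2\sum_i\cos k\theta_i$ and $d_k=kq^{-k/2}$. By Newton's identities,
$$\tau_k=-d_ka_k+(\text{a polynomial in }a_1,\dots,a_{k-1}).\tag{4.2}$$
Thus $\tau_1,\dots,\tau_g$ are coordinates on $W$. Their Jacobian is $g!\,D$, so
$$\mu=\frac{(2\pi)^{-g}}{g!}\,D\,d\tau=\frac{w}{d_1\cdots d_g}\,d\tau.\tag{4.3}$$
We will also use the identity
$$D^2=\prod_{\alpha\ne\alpha'}|e^{\mathrm i\alpha}-e^{\mathrm i\alpha'}|^{1/2}\prod_\alpha|2\sin\alpha|^{1/2},\tag{4.4}$$
where $\alpha,\alpha'$ range over the $2g$ angles $\pm\theta_i$.

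*Proof of Proposition 4.1(a).* Since $|\tau_k|\le2g$, formula (4.2) leaves at most $5g/d_k$ choices for $a_k$ once the earlier coefficients are fixed. This gives the bound on $|\mathcal W_g|$, in every degree.

Insert in (4.4) the inequality $|z-z'|\le r^{-1/2}|z-rz'|$, valid for $|z|=|z'|=1$, with $r=1-1/g$. Expanding the logarithms gives
$$\log D\le Cg\log g-\frac1{16}\sum_{k\le g}\frac{\tau_k^2}k .$$
If $\theta$ is unbalanced, the Erdős–Turán inequality yields $\sum_{k\le g}|\tau_k|/k\ge cg^{2/3}$. By Cauchy–Schwarz, $\sum_{k\le g}\tau_k^2/k\ge cg^{4/3}/\log g$. Therefore
$$D(\theta)\le\exp(-g^{5/4})\quad\text{for unbalanced }\theta.\tag{4.5}$$
Together with the bound on $|\mathcal W|$, this proves (a). ∎

Set $\Lambda(\theta)=\sum_{k\le g}q^{-k/4}|\tau_k|$. On $\mathrm{USp}(2g)$, a function which is $L$-Lipschitz for the Hilbert–Schmidt norm is subgaussian about its mean, with variance parameter $CL^2/g$ [25, Chapter 5]. The function $\tau_k$ is $k\sqrt{2g}$-Lipschitz and has mean $0$ or $-1$. So $\Lambda$ is $C\sqrt g$-Lipschitz with bounded mean, and
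$$\int e^{a\Lambda}\,d\mu\le C_a\qquad\text{for every fixed }a.\tag{4.6}$$

### 4.2. Good configurations

For $\lambda\ge1$, call $\theta$ *$\lambda$-good* if
$$|\theta_i-\pi i/g|\le\lambda g^{-1/3}\quad(1\le i\le g),\qquad \delta_i\ge g^{-13}/\lambda\quad(0\le i\le g).$$
By (4.5) and the bounds $\rho_1\le g$ and $\rho_2\le g^2$, the $1$-good configurations have $\mu$-measure $1-o(1)$.

For $k\le g$, define the positive definite matrix
$$G_k=\Big(\frac2g\sum_i\sin j\theta_i\,\sin l\theta_i\Big)_{1\le j,l\le k}.$$

**Lemma 4.2.** *Fix $\lambda$ and let $\theta$ be $\lambda$-good.*

(a) *For all $k\le g$, we have $\|G_k^{-1}\|\le2q^{k/10}$.*

(b) *Let $v$ be a real polynomial of degree less than $m$, with coefficients bounded by $e^{2m}$. Then $f_\theta+v$ lies in $W$ and is $2\lambda$-good, and $\frac12\le w(f_\theta+v)/w(f_\theta)\le2$.*

*Proof.* Suppose first that $g^{1/4}<k\le g$. Put $\phi_j=\theta_{\lceil jg/k\rceil}$ and $y_j=2\cos\phi_j$ for $1\le j\le k$. We claim that, uniformly in $i$ and $y\in[-2,2]$,
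$$\prod_{j\ne i}|y-y_j|\le e^{o(k)},\qquad\prod_{j\ne i}|y_i-y_j|\ge e^{-o(k)}.\tag{4.7}$$

We have $\phi_j=\pi j/k+O(g^{-1/3})$ and $\int_0^\pi\log|y-2\cos\phi|\,d\phi=0$. Hence $\frac1k\sum_j\log\max(|y-y_j|,\rho)$ tends to $0$, uniformly in $y$, as $g\to\infty$ and then $\rho\to0$. This gives the first bound.

For the second, it remains to control the terms with $|y_i-y_j|<\rho$. We use $|y_i-y_j|\ge c|\phi_i-\phi_j|^2$. The indices with $0<|i-j|\le C\lambda kg^{-1/3}$ each contribute $O(\log g)$ to the logarithm, so $o(k)$ in total. The others satisfy $|y_i-y_j|\ge c(|i-j|/k)^2$, and they contribute $O(k\sqrt\rho\log(1/\rho))$. This proves (4.7).

For (a), let $\psi(\phi)=\sum_{l\le k}b_l\sin l\phi$. Then
$$b^{\mathsf T}G_kb=\frac2g\sum_i\psi(\theta_i)^2,\qquad |b|^2=\frac2\pi\int_0^\pi\psi^2 .$$
By Koksma's inequality, these differ by at most $C\lambda g^{-1/3}\int|\psi\psi'|\le C\lambda g^{-1/3}k|b|^2$. This settles the case $k\le g^{1/4}$.

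For larger $k$, note that $\psi(\phi)/\sin\phi$ is a polynomial of degree less than $k$ in $2\cos\phi$. Lagrange interpolation at the $y_j$ and (4.7) give
$$\|\psi\|_\infty\le g^Ce^{o(k)}\max_i|\psi(\theta_i)|.$$
So $\|G_k^{-1}\|\le e^{o(k)}$, which proves (a).

For (b), take $k=g$. The points $y_i$ and $\pm2$ are at mutual distance at least $cg^{-26}/\lambda^2$. By (4.7), the two values $f_\theta(\sqrt q(y_i\pm g^{-40}))$ have modulus at least $q^{g/2}e^{-o(g)}$, and they have opposite signs. On $[-2\sqrt q,2\sqrt q]$ we have
$$|v|\le me^{2m}(2\sqrt q)^m\le q^{g/4}.$$
So adding $v$ moves each $y_i$ along the real axis by at most $g^{-40}$. This implies (b). ∎

An element of $\mathcal W$ might have extremely close roots. We separate them with the backward heat flow, a classical device. Put $\eta=g^{-10}$ and $t_*=\eta^2/(2g^2)$, and define the linear map
$$\mathcal Hf(x)=(1-\eta)^g\,\big(e^{-qt_*\partial^2}f\big)\Big(\frac x{1-\eta}\Big).$$

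**Lemma 4.3.** *If $f\in W$ is balanced, then $\mathcal Hf$ is $2$-good, its angles are within $Cg^{-5}$ of those of $f$, and $w(\mathcal Hf)\ge w(f)/2$.*

*Proof.* The roots $\sqrt q\,y_i(t)$ of $e^{-qt\partial^2}f$ obey $\dot y_i=2\sum_{j\ne i}(y_i-y_j)^{-1}$. If $d$ is a smallest gap between the $y_i$ at time $t$, then
$$\dot d\ge\frac4d-\frac4d\sum_{j<g}\frac1{j(j+1)}=\frac4{gd}.$$
So the roots stay real and distinct, and at time $t_*$ their gaps are at least $2\eta g^{-3/2}$. Also,
$$\frac d{dt}\sum_i\big(y_i(t)-y_i(0)\big)^2=4\sum_{i<j}\Big(1-\frac{y_i(0)-y_j(0)}{y_i(t)-y_j(t)}\Big)\le2g^2,$$
so $|y_i(t_*)-y_i(0)|\le\eta$.

The normalized roots $y_i'=(1-\eta)y_i(t_*)$ of $\mathcal Hf$ therefore satisfy
$$|y_i'-y_i(0)|\le4\eta,\qquad 2\pm y_i'\ge(1-\eta)(2\pm y_i(0))+\eta.$$
Finally, $\prod_{i<j}|y_i-y_j|$ increases with $t$, because the motion is a gradient flow for its logarithm. These estimates give all the assertions. ∎

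### 4.3. Rounding along flows

We attach to each good lattice point a cell whose Haar measure is comparable to its weight. The cells are built from flows which adjust one trace at a time. They are triangular, like the Knothe–Rosenblatt transport, and use the changes of variables familiar from loop equations [18].

Let $U_l=\sum_i\sin(l\theta_i)\,\partial_{\theta_i}$, and define on $W$
$$X_k=-\frac1{kg}\sum_{l\le k}(G_k^{-1})_{lk}\,U_l .$$
Since $U_l\tau_j=-jg\,(G_g)_{jl}$, we have
$$X_k\tau_j=0\quad(j<k),\qquad X_k\tau_k=1.\tag{4.8}$$
Write $\operatorname{div}$ for the divergence with respect to $\mu$.

**Lemma 4.4.** *Fix $\lambda$ and start from a $\lambda$-good $\theta$. Run the flows of $X_1,\dots,X_g$ once each, in any order, with $X_k$ run for a time in $[-d_k,d_k]$. The flows are well defined. Along the whole path, each $\delta_i$ changes by a factor $1+O(1/g)$ and $\Lambda$ changes by $O(1)$. The integrals of $|\operatorname{div}X_k|$ along the path have sum $O(1+\Lambda(\theta))$.*

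*Proof.* With $z=e^{\mathrm i\alpha}$ and $z'=e^{\mathrm i\alpha'}$, we have
$$(\sin l\alpha-\sin l\alpha')\cot\frac{\alpha-\alpha'}2=\operatorname{Re}\Big(z^l+z'^l+2\sum_{0<j<l}z^jz'^{\,l-j}\Big).$$
Differentiating (4.4) and using this identity gives
$$\operatorname{div}U_l=g\tau_l+\frac12\sum_{0<j<l}\tau_j\tau_{l-j}+\sum_i\sin l\theta_i\cot\theta_i .$$
Hence $|\operatorname{div}U_l|\le g\,(l+\sum_{j\le l}|\tau_j|)$.

Put $\Gamma_k=\|G_k^{-1}\|$. The coefficients of the $U_l$ in $X_k$ have $\ell^1$ norm at most $\Gamma_k/g$, and $\|U_lG_k\|\le4k^2$. Since $\sin l\phi$ vanishes at $0$ and $\pi$, we obtain, for $0\le i\le g$,
$$|X_k\log\delta_i|\le\frac{k\Gamma_k}g,\qquad|\operatorname{div}X_k|\le\Gamma_k\Big(k+\sum_{j\le k}|\tau_j|\Big)+\frac{4k^2\Gamma_k^2}g .$$

As long as the path is $2\lambda$-good, Lemma 4.2 gives $\Gamma_k\le2q^{k/10}$. Multiply the first bound by $d_k$ and sum over $k$. This shows that each gap changes by a factor $1+O(1/g)$, so the path never leaves the $2\lambda$-good set.

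Each angle then moves by $O(1/g)$, and $\tau_j$ moves by $O(j)$. This gives the statement about $\Lambda$. Multiplying the second bound by $d_k$ and summing gives the last statement. ∎

Let $\mathcal L$ be $\mathcal Z$ or $\mathcal H\mathcal Z$, and put $d_k'=d_k$ or $d_k'=(1-\eta)^kd_k$ respectively. By (4.2), once $\tau_1,\dots,\tau_{k-1}$ are fixed, the values of $\tau_k$ on $\mathcal L\cap W$ lie in a progression of step $d_k'$.

For a $4$-good $\theta\in\mathcal L$, let $\mathcal C(\theta)$ be the image of the box $\prod_k[-d_k'/2,d_k'/2)$ under
$$s\longmapsto e^{s_1X_1}\circ\dots\circ e^{s_gX_g}(\theta).\tag{4.9}$$

**Lemma 4.5.** *For each choice of $\mathcal L$, the cells $\mathcal C(\theta)$ are disjoint, and*
$$\mu(\mathcal C(\theta))=w(\theta)\,e^{O(1+\Lambda(\theta))}.$$

*Proof.* By (4.8), the first trace of the point (4.9) is $\tau_1(\theta)+s_1$. This determines both $\tau_1(\theta)$ and $s_1$. Undoing the flow of $X_1$, we recover $\tau_2(\theta)$ and $s_2$ in the same way, and so on. Thus the point determines $(\theta,s)$.

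Now work in the coordinates $\tau$. The field $X_k$ is tangent to the slices on which $\tau_1,\dots,\tau_{k-1}$ are constant, and its $k$th component is $1$. By Liouville's formula and downward induction on $k$, the Jacobian of (4.9) is the exponential of the sum of the integrals of the Euclidean divergences of the $X_k$.

By (4.3), adding $X_k\log w$ to the Euclidean divergence gives $\operatorname{div}X_k$. So the pullback of $\mu$ is
$$\frac{w(\theta)}{d_1\cdots d_g}\exp\Big(\sum_k\int_0^{s_k}\operatorname{div}X_k\Big)\,ds .$$
Conclude by Lemma 4.4 and $\prod_k(d_k'/d_k)=1-o(1)$. ∎

*Proof of Proposition 4.1(b), (c).* Let $\mathcal S$ be any set of $4$-good points of $\mathcal H\mathcal Z$, and let $\mathcal C(\mathcal S)$ be the union of their cells. Lemmas 4.4 and 4.5, Cauchy–Schwarz and (4.6) give
$$\sum_{\theta\in\mathcal S}w(\theta)\le\int_{\mathcal C(\mathcal S)}e^{C(1+\Lambda)}\,d\mu\le C\mu(\mathcal C(\mathcal S))^{1/2}.\tag{4.10}$$
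If $f\in\mathcal W\cap E$ is balanced, Lemmas 4.3 and 4.4 show that $\mathcal C(\mathcal Hf)\subset E^*$ and $w(f)\le2w(\mathcal Hf)$. Since $\mathcal H$ is injective, (b) follows.

For (c), extend $w$ by zero outside $W$. We use the identity
$$\sum_{f\in\mathcal Z}\Psi(f)=\sum_{f_0\in\mathcal Z}\mathbb E\,\Psi(f_0+u),$$
valid for all $\Psi\ge0$. Both $u$ and $\mathcal Hu$ satisfy the hypothesis of Lemma 4.2(b). Hence, whenever $f_0+u$ is a balanced element of $\mathcal W$, the polynomial $\mathcal Hf_0=\mathcal H(f_0+u)-\mathcal Hu$ is $4$-good and $w(f_0+u)\le4w(\mathcal Hf_0)$. The upper bound now follows from (4.10).

For the lower bound, choose $C$ so that the $1$-good configurations with $\Lambda\le C$ have measure at least $1/2$. From such a configuration, flow along $X_1$ for a time in $(-d_1/2,d_1/2]$ until $a_1$ is an integer. Then do the same for $X_2$ and $a_2$, and so on.

We reach a $2$-good $f_0\in\mathcal W$ with $\Lambda(f_0)=O(1)$, whose cell contains the starting point. By Lemma 4.5, the $2$-good elements of $\mathcal W$ therefore have total weight at least $c$. For each of them, Lemma 4.2(b) gives $f_0+u\in\mathcal W$ and $w(f_0+u)\ge w(f_0)/2$. This proves the lower bound. ∎

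## 5. Class numbers

Let $\mathfrak p$ denote a maximal ideal of $\mathbb Z[x]$. If its residue field has $N\mathfrak p=\ell^d$ elements, we say that $\mathfrak p$ lies above $\ell$ and has degree $d$. There are at most $\ell^d$ such ideals. Those above $\ell$ containing a given $f\in\mathcal Z$ correspond to the distinct irreducible factors of $f$ modulo $\ell$, so their degrees sum to at most $g$.

Define $\chi(\mathfrak p)\in\{-1,0,1\}$ by letting $1+\chi(\mathfrak p)$ be the number of roots $z$ of $z^2-xz+q$ in $\mathbb Z[x]/\mathfrak p$. For $\ell\ne p$, the equation $z^2-xz+q=0$ has $\ell-1$ solutions $(x,z)$ over $\mathbb F_\ell$. So $\chi$ sums to $-1$ over the ideals of norm $\ell$. Consequently, for $1\le y\le y'$,
$$\sum_{y<N\mathfrak p\le y'}\frac{\chi(\mathfrak p)}{N\mathfrak p^2}=O(y^{-1/2}),\qquad\sum_{N\mathfrak p\le e^{g^2}}\frac1{N\mathfrak p^2}\le2\log g+O(1).\tag{5.1}$$

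### 5.1. The mass formula

Let $\mathcal I$ be the set of irreducible elements of $\mathcal W$. For $f\in\mathcal I$, put
$$R^+=\mathbb Z[x]/(f),\qquad R=R^+[F]/(F^2-xF+q).$$
These are orders in a totally real field $K^+$ and a CM field $K$, and $R=\mathbb Z[F,V]$. For an order $O$, let $\zeta_O(s)=\prod_{\mathfrak m}(1-N\mathfrak m^{-s})^{-1}$, the product being over its maximal ideals. Define
$$L(s,f)=\frac{\zeta_R(s)}{\zeta_{R^+}(s)}=\prod_{\mathfrak p\ni f}\big(1-\chi(\mathfrak p)N\mathfrak p^{-s}\big)^{-1}.$$

By Honda–Tate theory, the simple ordinary isogeny classes of dimension $g$ correspond to the $f\in\mathcal I$ with $p\nmid f(0)$; see [15]. The Frobenius angles of such a class are the angles of $f$.

Fix an odd prime $\ell_0\ne p$ modulo which $q$ is a square, and $x_0\in\mathbb Z_{\ell_0}$ with $x_0^2=4q$. The following formula is essentially due to Howe [16].

**Lemma 5.1.** *Let $f\in\mathcal I$ with $p\nmid f(0)$. The elements of $\mathcal A_g$ in the corresponding isogeny class have total mass*
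$$e_f\,L(1,f)\,w(f)\,q^{g(g+1)/2},\qquad e_f\in\{0,1,2\}.$$
*If $f(x_0)$ has $\ell_0$-adic valuation one, then $e_f=1$.*

*Proof.* We use the description of Deligne [8] and Howe [15]:

- The varieties in the class correspond to fractional $R$-ideals $I$ up to scaling, and the endomorphism ring is $(I:I)$.
- Principal polarizations correspond to totally imaginary $\xi\in K$, positive for a certain fixed CM type, such that $\xi I$ is the trace dual of $\bar I$.
- Isomorphisms are given by $(I,\xi)\mapsto(yI,\xi/(y\bar y))$ with $y\in K^\times$.

The trace dual of $R$ is $\vartheta^{-1}R$, where $\vartheta=(F-V)f'(x)$. So $R$ is Gorenstein, and $(I:I)=R$ exactly when $I$ is invertible. We are therefore counting pairs $(I,a)$ with $I$ invertible and $I\bar I=aR$, where $a=(\xi\vartheta)^{-1}\in K^+$ has prescribed signs.

Consider the norm map from $\operatorname{Pic}R$ to the narrow Picard group of $R^+$. Let $e_f$ be the order of its cokernel if such a pair exists, and $0$ otherwise. By class field theory, the cokernel is a quotient of $\operatorname{Gal}(K/K^+)$. It is trivial if some local unit of $R^+$ is not a local norm from $K$, and in that case a pair exists.

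If $f(x_0)$ has valuation one, then the completion of $R^+$ at $(\ell_0,x-x_0)$ is a discrete valuation ring with uniformizer $x-x_0$. There $x^2-4q$ has valuation one. So $K/K^+$ is ramified at this prime, and $e_f=1$.

Let $\mathcal U$ be the unit group of $R^+$ and $\mathcal U_+$ its totally positive part. Let $\Omega$ be the group of roots of unity in $R$, which is the automorphism group of each pair. The narrow Picard group has order $|\operatorname{Pic}R^+|\,[\mathcal U_+:\mathcal U^2]$, and each ideal class that occurs carries $[\mathcal U_+:NR^\times]$ pairs up to isomorphism. The mass is therefore
$$\frac{e_f\,|\operatorname{Pic}R|}{|\Omega|\,\iota\,|\operatorname{Pic}R^+|},\qquad \iota=[NR^\times:\mathcal U^2]=[R^\times:\Omega\,\mathcal U].$$

The regulators satisfy $\operatorname{Reg}R=2^{g-1}\operatorname{Reg}R^+/\iota$. The analytic class number formula holds in its usual form for $\zeta_O$, with the Picard group, units and discriminant of $O$ [19]. So the mass equals
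$$e_f\,(2\pi)^{-g}L(1,f)\,\big(|\operatorname{disc}R|/\operatorname{disc}R^+\big)^{1/2}.$$
Since $|\operatorname{disc}R|=|N_{K/\mathbb Q}\vartheta|$, the square root is $q^{g(g+1)/4}D(f)$. ∎

### 5.2. Truncating the Euler product

Fix $0<\varepsilon\le1$ and let $Y=\exp(\varepsilon g^2)$. For any $f\in\mathcal Z$, put
$$L_Y(f)=\prod_{\mathfrak p\ni f,\ N\mathfrak p\le Y}\Big(1-\frac{\chi(\mathfrak p)}{N\mathfrak p}\Big)^{-1}.$$
Let $\Sigma_Y(f)$ be the sum of $1/N\mathfrak p$ over the $\mathfrak p\ni f$ of degree one with $\chi(\mathfrak p)=1$ and $\sqrt Y<N\mathfrak p\le Y$.

**Lemma 5.2.** *Let $f\in\mathcal I$.*

(a) *There is a constant $C_0$ such that, for all $Z>1$,*
$$\sum_{\mathfrak p\ni f,\ Z<N\mathfrak p\le e^{g^2}}\frac1{N\mathfrak p}\le\frac{C_0g^2}{\log Z}.$$

(b) *We have $L(1,f)\le C_\varepsilon L_Y(f)$.*

(c) *If $\Sigma_Y(f)\ge1/4$, then $L(1,f)\ge c_\varepsilon L_Y(f)$.*

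*Proof.* Put $\sigma=1+g^{-2}$, and note that $\log|\operatorname{disc}R|\le Cg^2$. The quotients $\zeta_R/\zeta_K$ and $\zeta_{R^+}/\zeta_{K^+}$ consist of $O(g)$ Euler factors above each prime $\ell$ dividing $\operatorname{disc}R$. For $s\ge1$, their logarithmic derivatives are therefore
$$O\Big(g\sum_{\ell\mid\operatorname{disc}R}\frac{\log\ell}\ell\Big)=O(g\log g).$$
In particular, they vary by bounded factors on $[1,\sigma]$.

Consider the completed forms of $s(s-1)\zeta_K$, of $s(s-1)\zeta_{K^+}$, and of the Hecke $L$-function $\zeta_K/\zeta_{K^+}$. These are entire. At real $s\ge1$, their logarithmic derivatives equal $\sum_\rho\operatorname{Re}(s-\rho)^{-1}\ge0$, the sum being over their zeros [17, Chapter 5]. It follows that, for $K'=K$ or $K^+$,
$$-\frac{\zeta_{K'}'}{\zeta_{K'}}(\sigma)\le Cg^2,\qquad\operatorname*{Res}_{s=1}\zeta_{K'}\le Cg^{-2}\zeta_{K'}(\sigma),\qquad L(1,f)\le CL(\sigma,f).\tag{5.2}$$

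The first inequality gives $\sum_{\mathfrak p\ni f}N\mathfrak p^{-\sigma}\log N\mathfrak p\le Cg^2$, and hence (a). It also bounds both
$$\sum_{\mathfrak p\ni f,\ N\mathfrak p>Y}N\mathfrak p^{-\sigma}\qquad\text{and}\qquad\sum_{\mathfrak p\ni f,\ N\mathfrak p\le Y}(N\mathfrak p^{-1}-N\mathfrak p^{-\sigma})$$
by $C_\varepsilon$. So $L(\sigma,f)\asymp_\varepsilon L_Y(f)$, which gives (b).

For (c), let $\kappa=\operatorname{Res}_{s=1}\zeta_K$. By (5.2) for $K^+$, it suffices to prove $g^2\kappa\ge c_\varepsilon\zeta_K(\sigma)$. For $X\ge1$, summing over the nonzero ideals of $O_K$,
$$\sum_{\mathfrak A}e^{-\log^2(N\mathfrak A/X)}=\frac{\sqrt\pi}{2\pi\mathrm i}\int_{(2)}\zeta_K(s)X^se^{s^2/4}\,ds\le C\kappa X+e^{Cg^2}.$$
Here we moved the contour to $\operatorname{Re}s=-1/2$, where the functional equation gives $|\zeta_K(s)|\le|\operatorname{disc}K|\,(C|s|)^{2g}$. Hence, for a large constant $C_1$ and any $C_2>C_1$,
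$$\sum_{C_1g^2\le\log N\mathfrak A\le C_2g^2}\frac1{N\mathfrak A}\le CC_2g^2\kappa+e^{-g^2}.\tag{5.3}$$

We now bound the left side from below. By (5.2) and Markov's inequality, the ideals with $\log N\mathfrak B\le Cg^2$ satisfy $\sum1/N\mathfrak B\ge\zeta_K(\sigma)/2$. By hypothesis, the primes of $O_K$ with norm in $(\sqrt Y,Y]$ satisfy $\sum1/N\mathfrak P\ge1/5$, since primes dividing the discriminant contribute only $O(g^3/\sqrt Y)$ to $\Sigma_Y(f)$.

Multiply each $\mathfrak B$ by $\lceil2C_1/\varepsilon\rceil$ such primes. The products lie in the range of (5.3), for some $C_2$ depending on $\varepsilon$. Each product arises $O_\varepsilon(1)$ times, because it has $O_\varepsilon(1)$ prime factors of norm above $\sqrt Y$. So the left side of (5.3) is at least $c_\varepsilon\zeta_K(\sigma)$. As $\zeta_K(\sigma)\ge1$, this proves (c). ∎

### 5.3. A level of distribution

We now show that the events $\{f_0+u\in\mathfrak p\}$ behave independently, up to norms as large as a power of the discriminant. The obstructions to equidistribution come from polynomials of small Mahler measure. This idea goes back to Konyagin [21] and was used for random polynomials by Breuillard and Varjú [6].

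Let $Q=\exp(\varepsilon_0g^2)$, where $\varepsilon_0$ is a small absolute constant. Call an ideal $\mathfrak a\subset\mathbb Z[x]$ *admissible* if it is a product of distinct maximal ideals, $N\mathfrak a\le Q$, and its factors above each prime have total degree at most $m/2$. Write $\omega(\mathfrak a)$ for the number of its factors.

By the Chinese remainder theorem, an admissible ideal contains a monic polynomial of degree at most $m/2$. So the monomials $x^j$ with $j<m/2$ generate the group $\mathbb Z[x]/\mathfrak a$.

**Lemma 5.3.** *If $\varepsilon_0$ is small enough, then for every fixed $\nu\ge1$, uniformly in $f_0\in\mathcal Z$,*
$$\sum_{\mathfrak a\ \mathrm{admissible}}\frac{\nu^{\omega(\mathfrak a)}}{N\mathfrak a}\,\Big|\mathbb P(f_0+u\in\mathfrak a)-\frac1{N\mathfrak a}\Big|\le e^{-cg}.$$

*Proof.* A homomorphism $\psi:\mathbb Z[x]/\mathfrak a\to\mathbb R/\mathbb Z$ has a conductor $\mathfrak b\mid\mathfrak a$, the product of the maximal ideals on whose residue fields it is nonzero. Call $\psi$ *small* if $\psi(x^j)$ is within $H^{-1/2}$ of $0$ for every $j<m$. If $\psi$ is not small, the definition (4.1) gives $|\mathbb Ee^{2\pi\mathrm i\psi(u)}|\le H^{-g}$.

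Let $\beta(\mathfrak b)$ count the small $\psi$ of conductor $\mathfrak b$. By Fourier inversion and (5.1), the sum in the lemma is at most
$$g^{3\nu}\Big(QH^{-g}+\sum_{\mathfrak b\ne(1)\ \mathrm{admissible}}\frac{\nu^{\omega(\mathfrak b)}\beta(\mathfrak b)}{N\mathfrak b^2}\Big).\tag{5.4}$$
The term $QH^{-g}$ is negligible.

*Step 1: the number of small characters.* Put $B=\lfloor H^{1/4}\rfloor$. Let $r=r(\mathfrak b)$ be the least degree of a nonzero $P_0\in\mathfrak b$ with coefficients in $[-B,B]$.

The polynomials of degree less than $r$ with coefficients in $\{0,\dots,B\}$ are distinct modulo $\mathfrak b$. Hence $B^r\le Q$, and so $r\le500\varepsilon_0g\le m/5$. For small $\psi$, the average of $e^{2\pi\mathrm i\psi}$ over these polynomials has modulus at least $1/2$. Parseval's identity gives
$$\beta(\mathfrak b)\le4B^{-r}N\mathfrak b.\tag{5.5}$$

*Step 2: a linear recurrence.* Suppose that $\psi$ is small, with conductor $\mathfrak b\ne(1)$. For $j<m$, let $y_j\in[-H^{-1/2},H^{-1/2}]$ represent $\psi(x^j)$. These rational numbers are not all zero, by admissibility.

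For $j+r<m$, the number $\sum_iP_{0,i}\,y_{i+j}$ is an integer of modulus less than one, so it vanishes. Thus $r\ge1$, and $(y_j)$ extends to an infinite linear recurrence sequence. Let $P$ be its minimal polynomial, normalized to be primitive in $\mathbb Z[x]$. Its degree $s$ satisfies $1\le s\le r$.

We have $\psi(x^jP)=0$ for $j<m/2$, so $\psi$ vanishes on all multiples of $P$. Since $\psi$ has conductor $\mathfrak b$, this forces $P\in\mathfrak b$.

*Step 3: the Mahler measure of $P$.* Let $k=\lfloor m/2\rfloor$, and consider the Hankel matrices $M_l=(y_{l+i+j})_{0\le i,j<s}$ for $l=0$ and $l=k$. All the indices involved are less than $m$. By minimality, $M_0$ is invertible, and $M_0^{-1}M_k$ is the matrix of multiplication by $x^k$ on $\mathbb Q[x]/(P)$. So the roots of
$$\Pi(z)=N\mathfrak b\cdot\det(zM_0-M_k)$$
are the $k$th powers of the roots of $P$.

We claim that $\Pi$ has integer coefficients. The row vectors $v\in\mathbb Z^s$ with $\sum v_ix^i\in\mathfrak b$ form a lattice whose index divides $N\mathfrak b$. For each of them, $vM_0$ and $vM_k$ are integral. Multiplying $zM_0-M_k$ on the left by a basis matrix of this lattice proves the claim.

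On the unit circle, $|\Pi|\le N\mathfrak b\,(2sH^{-1/2})^s\le Q$, so $\Pi$ has Mahler measure at most $Q$. The logarithmic Mahler measure of a primitive integer polynomial is the sum of the absolute logarithmic heights of its roots, and taking $k$th powers multiplies these heights by $k$. Hence $P$ has Mahler measure at most $Q^{1/k}$.

*Step 4: summation.* The coefficients of $P$ are at most $2^rQ^{1/k}$ in modulus. For given $r$, there are therefore at most $\exp(C\varepsilon_0gr)$ possibilities for $P$, with $C$ absolute.

Each such $P$ is primitive, so it lies in at most $r$ maximal ideals above each prime. Thus
$$\sum_{\mathfrak b\ni P\ \mathrm{admissible}}\frac{\nu^{\omega(\mathfrak b)}}{N\mathfrak b}\le\prod_{\ell\le Q}\Big(1+\frac\nu\ell\Big)^r\le g^{3\nu r}.$$
By (5.5), the sum over $\mathfrak b$ in (5.4) is at most
$$4\sum_{r\ge1}\big(B^{-1}e^{C\varepsilon_0g}g^{3\nu}\big)^r.$$
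Since $B\ge e^{g/500}$, this is exponentially small in $g$ when $\varepsilon_0$ is small enough. ∎

### 5.4. Moments of the Euler product

**Lemma 5.4.** *There is $\varepsilon>0$ such that the following holds for $Y=\exp(\varepsilon g^2)$ and $f=f_0+u$, uniformly in $f_0\in\mathcal Z$ and $a>0$:*
$$\mathbb E\big[L_Y(f)^2\,\mathbf 1_{f\in\mathcal I}\big]\le C,\qquad\mathbb P\big(L_Y(f)<a\big)\le Ca+o(1),\qquad\mathbb P\big(\Sigma_Y(f)<\tfrac14\big)=o(1).$$

*Proof.* The ideals $\mathfrak p\ni f$ of degree above $\sqrt g$ satisfy $\sum1/N\mathfrak p\le g\sum_\ell\ell^{-\sqrt g}=o(1)$. We discard them throughout.

*Step 1: a crude bound.* Let $S^*$ be the sum of $1/N\mathfrak p$ over the $\mathfrak p\ni f$ of norm at most $e^{g^2}$. We claim that, for some constant $A$,
$$\mathbb E\big[e^{8S^*}\mathbf 1_{f\in\mathcal I}\big]\le g^A.\tag{5.6}$$

Suppose that $f\in\mathcal I$ and $S^*\ge t>0$, and define $Z$ by $\log Z=2C_0g^2/t$. By Lemma 5.2(a), the ideals of norm at most $Z$ contribute at least $t/2$ to $S^*$. Above each prime, split these ideals into at most $300$ groups of total degree at most $m/2$, and keep a group with the largest contribution. The ideals kept contribute at least $t/600$.

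Let $k=\lfloor c_1t\rfloor$, where $c_1=\min(\varepsilon_0/(2C_0),1/1200)$. Every product $\mathfrak a$ of $k$ distinct kept ideals is admissible. Since $1/N\mathfrak p\le1/2$, these products satisfy
$$\sum\frac1{N\mathfrak a}\ge\frac{(t/600-k/2)^k}{k!}\ge1.$$
By Markov's inequality, Lemma 5.3 and (5.1),
$$\mathbb P(S^*\ge t,\ f\in\mathcal I)\le\nu^{-k}\,\mathbb E\sum_{\mathfrak a\ni f\ \mathrm{admissible}}\frac{\nu^{\omega(\mathfrak a)}}{N\mathfrak a}\le2\nu^{-k}g^{3\nu}.$$
Taking $\nu=e^{9/c_1}$ and integrating in $t$ proves (5.6).

*Step 2: small and large norms.* Choose an even integer $J\ge\max(2,4A)$ and put $\varepsilon=\varepsilon_0/J$. Let $b_{\mathfrak p}=-\log(1-\chi(\mathfrak p)/N\mathfrak p)$, so that $|b_{\mathfrak p}|\le2/N\mathfrak p$. Write
$$\log L_Y(f)=S_1+S_2+o(1),$$
where $S_1$ and $S_2$ are the sums of $b_{\mathfrak p}\mathbf 1_{f\in\mathfrak p}$ over $N\mathfrak p\le\sqrt g$ and over $\sqrt g<N\mathfrak p\le Y$.

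The product of all maximal ideals of norm at most $\sqrt g$ is admissible. Indeed, its degree above each prime is at most $2\sqrt g$, and its norm is at most $e^{Cg}$. Expanding $e^{\lambda S_1}$ as a sum over the divisors of this product, Lemma 5.3 and (5.1) give, for fixed real $\lambda$,
$$\mathbb Ee^{\lambda S_1}=\prod_{N\mathfrak p\le\sqrt g}\Big(1+\frac{e^{\lambda b_{\mathfrak p}}-1}{N\mathfrak p}\Big)+o(1)\le C_\lambda.\tag{5.7}$$

Any product of at most $J$ distinct ideals occurring in $S_2$ is admissible. By Lemma 5.3, up to an error $O(e^{-cg})$ we may compute $\mathbb ES_2^J$ as if the events $\{f\in\mathfrak p\}$ were independent with probabilities $1/N\mathfrak p$.

In that model, the mean of $S_2$ is $O(g^{-1/4})$ by (5.1). Its cumulant of order $j\ge2$ is $O(\sum_{N\mathfrak p>\sqrt g}N\mathfrak p^{-j-1})=O(g^{-j/4})$. Therefore
$$\mathbb P(|S_2|>1)\le\mathbb ES_2^J\le Cg^{-J/4}.\tag{5.8}$$

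*Step 3: conclusion.* For the first assertion, use (5.7) with $\lambda=2$ on the event $|S_2|\le1$. On its complement, use $L_Y\le Ce^{2S^*}$, Cauchy–Schwarz, (5.6) and (5.8).

The second assertion follows from (5.8) and from (5.7) with $\lambda=-1$.

For the third, note that $\ell/2+O(1)$ of the ideals of norm $\ell\ne p$ have $\chi=1$. By Lemma 5.3 and Mertens' theorem, $\Sigma_Y(f)$ has mean $\frac12\log2+o(1)$ and variance $o(1)$. Since $\frac12\log2>\frac14$, Chebyshev's inequality concludes the proof. ∎

### 5.5. Proof of the comparison theorem

*Proof of Theorem 1.4.* Take $Y$ as in Lemma 5.4, and set $e_f=0$ when $p\mid f(0)$. By Lemma 5.1,
$$q^{-g(g+1)/2}|\mathcal A_g|=\sum_{f\in\mathcal I}e_f\,L(1,f)\,w(f).\tag{5.9}$$

*Upper bound.* We first show that
$$\sum_{f\in\mathcal I}L(1,f)^2\,w(f)\le C.\tag{5.10}$$
For balanced $f$, this follows from Lemma 5.2(b), Proposition 4.1(c) and Lemma 5.4. For unbalanced $f$, it follows from Proposition 4.1(a) and the trivial bound
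$$L_Y(f)\le\prod_{\ell\le Y}(1-1/\ell)^{-g}\le e^{Cg\log g}.$$
The total weight of $\mathcal W$ is bounded, by Proposition 4.1(a) and (b). So Cauchy–Schwarz bounds (5.9) from above.

*Lower bound.* Let $\Phi$ be the indicator of the set of $f\in\mathcal Z$ such that:

1. $p\nmid f(0)$, and $f(x_0)$ has $\ell_0$-adic valuation one;
2. $L_Y(f)\ge a$ and $\Sigma_Y(f)\ge1/4$;
3. $f$ has no factor in $\mathcal W_j$ with $1\le j\le\log^2g$.

Take $f=f_0+u$. The first condition has probability bounded below, because $u_0$ is asymptotically uniform modulo $p\ell_0^2$. The second fails with probability at most $Ca+o(1)$, by Lemma 5.4.

The third fails with probability $o(1)$. Indeed, there are at most $\exp(C\log^4g)$ possible factors, and given the other coefficients, each divides $f$ for at most one value of $u_0$.

Choose $a$ to be a small constant. Proposition 4.1(c) then gives $\sum_{f\in\mathcal W}w(f)\Phi(f)\ge c$. By Proposition 4.1(a), the reducible polynomials in this sum have total weight at most
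$$e^{Cg\log g}\sum_{\log^2g<j\le g/2}q^{-j(g-j)/2}=o(1).$$
The remaining ones have $e_f=1$ by Lemma 5.1, and $L(1,f)\ge c$ by Lemma 5.2(c). So (5.9) is bounded below. This proves the estimate for $|\mathcal A_g|$.

*Comparison.* Let $E\subset W$. The lower bound just obtained, Cauchy–Schwarz and (5.10) give
$$\mathbb P_g(\theta\in E)\le C\sum_{f\in\mathcal I\cap E}L(1,f)\,w(f)\le C\Big(\sum_{f\in\mathcal W\cap E}w(f)\Big)^{1/2}.$$
By Proposition 4.1(a) and (b), the right side is at most $C\mu(E^*)^{1/4}+e^{-g}$. ∎

## References

[1] J. D. Achter, S. A. Altuğ, L. Garcia and J. Gordon. Counting abelian varieties over finite fields via Frobenius densities. *Algebra Number Theory* **17** (2023).

[2] G. Ben Arous and P. Bourgade. Extreme gaps between eigenvalues of random matrices. *Ann. Probab.* **41** (2013), 2648–2681.

[3] J. Bergström, A. Diaconu, D. Petersen and C. Westerland. Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions. arXiv:2302.07664.

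[4] A. Bondarenko and W. Heap. Half-sized gaps between zeros of the Riemann zeta function. arXiv:2610.26038.

[5] P. Bourgade. Extreme gaps between eigenvalues of Wigner matrices. *J. Eur. Math. Soc.* **24** (2022).

[6] E. Breuillard and P. P. Varjú. Irreducibility of random polynomials of large degree. *Acta Math.* **223** (2019).

[7] P. Deift, A. Its, I. Krasovsky and X. Zhou. The Widom–Dyson constant for the gap probability in random matrix theory. *J. Comput. Appl. Math.* **202** (2007), 26–47.

[8] P. Deligne. Variétés abéliennes ordinaires sur un corps fini. *Invent. Math.* **8** (1969).

[9] S. A. DiPippo and E. W. Howe. Real polynomials with all roots on the unit circle and abelian varieties over finite fields. *J. Number Theory* **73** (1998).

[10] B. Durkan and A. Pearce-Crump. Small and large gaps between zeros of Dirichlet $L$-functions. arXiv:2610.28527.

[11] A. Entin, E. Roditty-Gershon and Z. Rudnick. Low-lying zeros of quadratic Dirichlet $L$-functions, hyper-elliptic curves and random matrix theory. *Geom. Funct. Anal.* **23** (2013).

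[12] D. Faifman and Z. Rudnick. Statistics of the zeros of zeta functions in families of hyperelliptic curves over a finite field. *Compos. Math.* **146** (2010).

[13] R. Feng and D. Wei. Large gaps of CUE and GUE. arXiv:1807.02149.

[14] E.-U. Gekeler. Frobenius distributions of elliptic curves over finite prime fields. *Int. Math. Res. Not.* (2003).

[15] E. W. Howe. Principally polarized ordinary abelian varieties over finite fields. *Trans. Amer. Math. Soc.* **347** (1995).

[16] E. W. Howe. Variations in the distribution of principally polarized abelian varieties among isogeny classes. *Ann. H. Lebesgue* **5** (2022).

[17] H. Iwaniec and E. Kowalski. *Analytic Number Theory*. Amer. Math. Soc., 2004.

[18] K. Johansson. On fluctuations of eigenvalues of random Hermitian matrices. *Duke Math. J.* **91** (1998).

[19] B. W. Jordan and B. Poonen. The analytic class number formula for 1-dimensional affine schemes. *Bull. Lond. Math. Soc.* **52** (2020).

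[20] N. M. Katz and P. Sarnak. *Random Matrices, Frobenius Eigenvalues, and Monodromy*. Amer. Math. Soc., 1999.

[21] S. V. Konyagin. Estimates for Gaussian sums and Waring's problem modulo a prime. *Trudy Mat. Inst. Steklov.* **198** (1992).

[22] J. C. Lagarias and B. Rodgers. Higher correlations and the Alternative Hypothesis. arXiv:1905.12123.

[23] B. Landon, P. Lopatto and J. Marcinek. Comparison theorem for some extremal eigenvalue statistics. *Ann. Probab.* **48** (2020).

[24] M. Lipnowski and J. Tsimerman. How large is $A_g(\mathbb F_q)$? *Duke Math. J.* **167** (2018).

[25] E. S. Meckes. *The Random Matrix Theory of the Classical Compact Groups*. Cambridge Univ. Press, 2019.

[26] J. Miller, P. Patzt, D. Petersen and O. Randal-Williams. Uniform twisted homological stability. arXiv:2402.00354.

[27] J. Vinson. *Closest spacing of eigenvalues*. Ph.D. thesis, Princeton Univ., 2001.

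[28] S. G. Vlăduţ. Isogeny class and Frobenius root statistics for abelian varieties over finite fields. *Mosc. Math. J.* **1** (2001).
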